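# Electrical impedance tomography without nonlinearity conditions: no spurious minima, an exact convex formulation, and global convergence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove three results on the infinite-dimensional Calderón problem in every dimension $d\ge2$. First, the least-squares functional has no spurious local minima: every critical point with nonzero residual is a saddle of infinite Morse index. Second, the tangential cone condition, on which the classical convergence theory of iterative regularization rests, is false near every smooth conductivity. Third, for conductivities known near the boundary and with bounded Schrödinger potential, the problem is equivalent to an explicit linear semidefinite feasibility problem. Under Sobolev smoothness, the projected Landweber iteration for that problem converges from every starting point, at a logarithmic rate.

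## 1. Introduction

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded domain with smooth connected boundary. A *conductivity* is a positive Lipschitz function $\sigma$ on $\overline\Omega$. Electrical impedance tomography (EIT) seeks $\sigma$ from the Dirichlet-to-Neumann map $\Lambda_\sigma$ of $\operatorname{div}(\sigma\nabla u)=0$. It is usually solved by iteration, and the basic question is whether this can be justified.

### 1.1 Previous results

**Nonlinearity conditions.** The classical local theory [HNS] assumes that the forward map $F$ satisfies the tangential cone condition
$$\|F(\tilde\sigma)-F(\sigma)-F'(\sigma)(\tilde\sigma-\sigma)\|\le c\,\|F(\tilde\sigma)-F(\sigma)\|.\tag{1}$$
For EIT this is known on finite-dimensional classes [LR, HQS] and for special pairs, such as ordered ones [Ki]. The general case is stated as open in [Ki, APPW].

Kaltenbacher [Ka] instead enlarges the set of unknowns to obtain a range invariance condition. For $d=3$ and $\sigma^\dagger\in B^{s_2}_{2,\infty}$, with $5/2<s_1<7/2$ and $s_1<s_2<2s_1-1$, she obtains the $H^{s_1}$ rate
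$$|\log\delta|^{-(s_2-s_1)(2s_1-3)/(2s_1-2)}$$
at noise level $\delta$. Her schemes are local. Each of them, including each Newton step, requires global minimization of a functional containing a nonlinear change of variables.

**Local minima.** The least-squares functional is widely believed to have many spurious minima (see [H1]). Alberti, Petit, Poon and Waldspurger [APPW] questioned this. They exclude spurious critical points for radial conductivities with two unknown values, and conditionally for finitely many.

**Convex formulations.** Harrach [H1] proved equivalence to a convex program for finitely many pixels, with a non-explicit cost vector; see also [H2]. Alberti, Petit and Sanna [APS] proposed a lifting that is exact under a source condition, whose validity for the Calderón problem they leave open. Carleman convexification [KLZ, KLY] uses a truncated expansion or a viscosity term.

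**Direct methods.** The $\bar\partial$ methods [N, KLMS, KR] are global and have logarithmic rates. They compute complex geometrical optics (CGO) solutions explicitly. Rates better than logarithmic are impossible [M].

### 1.2 The least-squares functional

Fix finitely or infinitely many boundary patterns $f_j$. Assume that $c\mapsto\sum c_jf_j$ is bounded and injective from $\ell^2$ into $H^{1/2}(\partial\Omega)/\mathbb R$ (voltages), or into the mean-free part of $H^{-1/2}(\partial\Omega)$ (currents). Put, respectively,
$$F(\sigma)=(\langle\Lambda_\sigma f_i,f_j\rangle)_{ij}\qquad\text{or}\qquad F(\sigma)=-(\langle f_i,\Lambda_\sigma^{-1}f_j\rangle)_{ij}.$$
This includes partial data and finitely many measurements. The patterns are *complete* if their span is dense. For a symmetric matrix $y$ let
$$J_y(\sigma)=\tfrac12\|F(\sigma)-y\|_{\rm HS}^2 ,$$
where HS denotes the Hilbert–Schmidt norm. We consider $J_y$ where it is finite.

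**Theorem A.** *Let $\sigma$ be a conductivity with $0<J_y(\sigma)<\infty$, and let $B\Subset\Omega$ be a ball. If $J_y'(\sigma)h=0$ for all $h\in C_c^\infty(B)$, then $J_y''(\sigma)$ is negative definite on subspaces of $C_c^\infty(B)$ of every finite dimension.*

**Corollary.** *Let the patterns be complete and let $\sigma^\dagger$ be a conductivity.*

1. *$\sigma^\dagger$ is the only local minimizer, and the only second-order critical point, of $J_{F(\sigma^\dagger)}$.*
2. *Let $\|y_n-F(\sigma^\dagger)\|_{\rm HS}\to0$. Let $\sigma_n$ be uniformly Lipschitz, uniformly positive, and equal to $\sigma^\dagger$ outside a fixed compact subset of $\Omega$. If $J_{y_n}'(\sigma_n)h\to0$ and $\liminf J_{y_n}''(\sigma_n)(h,h)\ge0$ for every $h\in C_c^\infty(B)$, then $\sigma_n\to\sigma^\dagger$ uniformly.*

Some regularity is necessary in the corollary, since uniqueness fails for bounded measurable conductivities when $d=3$ [O].

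**Theorem B.** *Let the conductivity $\sigma^\dagger$ be smooth in a ball $B\Subset\Omega$.*

1. *There are $h_k\to0$ in $C_c^\infty(B)$ such that, for every $c<\infty$, inequality (1) fails for large $k$ for the pair $\sigma^\dagger,\sigma^\dagger+h_k$, taken in either order.*
2. *There are $h_k\to0$ in $C_c^\infty(B)$ with*
$$\langle F'(\sigma^\dagger+h_k)h_k,\ F(\sigma^\dagger+h_k)-F(\sigma^\dagger)\rangle_{\rm HS}<0 .$$
3. *Suppose $\sigma^\dagger$ is constant and the potentials $x_1,x_2$ are generated by $\ell^2$ combinations of the patterns. Then there are $h_k\to0$ in $C_c^\infty(B)$ with $F(\sigma^\dagger+h_k)-F(\sigma^\dagger)\notin\overline{\operatorname{ran}F'(\sigma^\dagger)}$.*

Part 2 disproves the weak cone conditions listed in [Ki]. It also shows that a Landweber step from $\sigma^\dagger+h_k$ increases the error, whatever the step size and the Hilbert norm defining the method. Part 3 shows that range invariance fails for the unextended problem.

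### 1.3 An exact convex formulation

As in [Ka], suppose that $\sigma^\dagger=1$ outside a compact set $\Omega_0\subset\Omega$. Suppose also that
$$q^\dagger:=\Delta\sqrt{\sigma^\dagger}\big/\sqrt{\sigma^\dagger}\quad\text{satisfies}\quad|q^\dagger|\le M ,$$
where $M$ is known and arbitrarily large.

Now let $(f_j)_{j\ge1}$ be an orthonormal basis of $H^d(\partial\Omega)$, with the norm scaled so that $f_1\equiv1$. We write $\|f\|$ for this norm. Let $u_f^0$ be the harmonic extension of $f$, and let $\psi_f$ solve $\Delta\psi=q^\dagger\psi$ with trace $f$. Abbreviate $u_j^0=u^0_{f_j}$ and $\psi_j=\psi_{f_j}$, so that $\psi_1=\sqrt{\sigma^\dagger}$. The maximum principle, applied to $u_f^0$ and to $\psi_f/\sqrt{\sigma^\dagger}$, gives
$$\sum_j\big(u_j^0(x)^2+\psi_j(x)^2\big)\le C.\tag{2}$$
The data are
$$y_{ij}=\langle(\Lambda_{\sigma^\dagger}-\Lambda_1)f_j,f_i\rangle=\int_\Omega q^\dagger\psi_j\,u_i^0 .$$

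Let $G$ be the inverse of $-\Delta$ with zero Dirichlet data. Let $\tilde H^s$ consist of the functions in $H^s(\mathbb R^d)$ supported in $\overline\Omega$, and put $\mathbb X_s=\mathbb R\times\tilde H^s\times\ell^2(\tilde H^s)$. For $z=(t,q,w)\in\mathbb X_s$ define the linear expressions
$$u_j(z)=t\,u_j^0-Gw_j,\qquad Dz=\Big(t,\big(\textstyle\int_\Omega w_ju_i^0\big)_{ij}\Big),$$
$$a(z)=(q,w_1,w_2,\dots),\qquad b(z)=(t,u_1(z),u_2(z),\dots).$$
The true state $z^\dagger=(1,q^\dagger,(q^\dagger\psi_j)_j)$ satisfies
$$u_j(z^\dagger)=\psi_j,\qquad Dz^\dagger=(1,y),\qquad a(z^\dagger)=q^\dagger b(z^\dagger).$$

For a positive semidefinite trace-class operator $X=\sum_nz_n\otimes z_n$ on $\mathbb X_s$, set
$$\mathcal DX=DXD^*,\qquad \mathcal CX(x)=\sum_n\big[a(z_n)\otimes a(z_n)-M^2\,b(z_n)\otimes b(z_n)\big](x).$$
Thus $\mathcal CX(x)$ is a symmetric operator on $\ell^2$ for almost every $x$. Both maps are linear in $X$ and independent of the data. With $Y=(1,y)\otimes(1,y)$, consider the problem
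$$X\succeq0,\qquad\mathcal DX=Y,\qquad\mathcal CX(x)\preceq0\ \text{ for a.e. }x\in\Omega.\tag{SDP}$$
The conductivity is read off from the first column of $X$:
$$\sigma(X)=u_1\big(X(1,0,0)\big)^2 .$$
Clearly $X^\dagger=z^\dagger\otimes z^\dagger$ solves (SDP), and $\sigma(X^\dagger)=\sigma^\dagger$.

**Theorem C.** **(a) Exactness.** *$X^\dagger$ is the only trace-class solution of (SDP) on $\mathbb X_0$.*

*Assume further that $\sigma^\dagger\in H^{s+2}(\Omega)$ with $s>d/2$. Fix $R\ge\|z^\dagger\|_{\mathbb X_s}$ and let $\mathcal K=\{X\succeq0\text{ on }\mathbb X_s:\operatorname{tr}X\le R^2\}$. Let $\theta=1$ if $d\ge3$, and fix any $\theta\in(0,\frac12)$ if $d=2$. Let $0\le r\le s$.*

**(b) Stability.** *Write $(\cdot)_+$ for the positive part of a symmetric operator. If $X\in\mathcal K$, $0<\eta\le\frac12$ and*
$$\|\mathcal DX-Y\|_{\rm HS}^2+\int_\Omega\|(\mathcal CX(x))_+\|_{\rm HS}^2\,dx\le\eta^2,$$
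*then $\|\sigma(X)-\sigma^\dagger\|_{H^{r+2}}\le C\,|\log\eta|^{-\theta(s-r)}$.*

**(c) Global convergence.** *Let $\|y^\delta-y\|_{\rm HS}\le\delta$ with $0\le\delta\le1$, and put $Y^\delta=(1,y^\delta)\otimes(1,y^\delta)$. Take any $X_0\in\mathcal K$ and $0<\omega\le\|(\mathcal D,\mathcal C)\|^{-2}$, and iterate*
$$X_{k+1}=P_{\mathcal K}\Big(X_k-\omega\,\mathcal D^*(\mathcal DX_k-Y^\delta)-\omega\,\mathcal C^*(\mathcal CX_k)_+\Big),$$
*with adjoints and projection taken in the Hilbert–Schmidt inner product. Then for all $k\ge1$,*
$$\|\sigma(X_k)-\sigma^\dagger\|_{H^{r+2}}\le C\,\big[\log\big(2+\min\{k,1/\delta\}\big)\big]^{-\theta(s-r)}.$$

*The constants depend only on $\Omega,\Omega_0,M,R,s,r,\theta,\omega$.*

The projection $P_{\mathcal K}$ is soft thresholding of eigenvalues. A step therefore uses only fixed linear maps and spectral truncation. CGO solutions appear only in the proof.

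For $d=3$ and $\sigma^\dagger\in H^{s_2}$ with $s_2>7/2$, the $H^{s_1}$ rate is $|\log\delta|^{-(s_2-s_1)}$. This improves the exponent in [Ka] and needs no initial guess.

**Scope.** Theorem A concerns the functional without constraints or penalty, and does not prevent unregularized iterates from becoming unbounded. Convergence of the unlifted Landweber iteration remains undecided. Theorem C makes no claim about practical efficiency.

**Sources of ideas.** The oscillatory perturbations come from small-amplitude homogenization [T]. Lifting was proposed for this problem in [APS], with different variables and constraints. The $w_j$ are contrast sources [BK], and relaxations of local quadratic constraints have been used for bounds in optical design [KM]. The iteration is Byrne's CQ algorithm [By]. Section 5 builds on [SU, Bu], and averages over frames in the spirit of [HT].

## 2. Derivatives of the forward map

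Fix a conductivity $\sigma$. In Sections 2–4, $u_j$ denotes the potential generated by the pattern $f_j$ of Section 1.2. The map
$$U:\ell^2\to L^2(\Omega;\mathbb R^d),\qquad Uc=\sum c_j\nabla u_j,$$
is bounded and injective.

Let $V=H^1_0(\Omega)$ for voltages and $V=H^1(\Omega)/\mathbb R$ for currents. Define the bounded self-adjoint operator $N$ by $NE=\nabla v$, where $v\in V$ solves $\int\sigma\nabla v\cdot\nabla\phi=\int E\cdot\nabla\phi$ for all $\phi\in V$.

For $\kappa>1$, solutions in a ball $B_{\kappa\rho}\subset\Omega$ satisfy the interior estimate
$$\sup_{B_\rho}|\nabla u|^2\le C_\kappa\rho^{-d}\int_{B_{\kappa\rho}}|\nabla u|^2 .$$
Let $\mathcal S_\rho\subset L^2(B_\rho;\mathbb R^d)$ be the closed space of gradients of solutions. The estimate bounds $\sum_j|e_j(x)|^2$ on $B_\rho$ for an orthonormal basis $(e_j)$ of $\mathcal S_{\kappa\rho}$. Integrating gives
$$\|\text{restriction}:\mathcal S_{\kappa\rho}\to\mathcal S_\rho\|_{\rm HS}\le C_\kappa,\quad\text{uniformly in }\rho.\tag{3}$$
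For the same reason, $1_KU$ is Hilbert–Schmidt for compact $K\subset\Omega$.

The weak formulations give $U_{\sigma+h}=U-NhU_{\sigma+h}$ and $F(\sigma+h)-F(\sigma)=U^*hU_{\sigma+h}$. For small $h\in L^\infty$ supported in $K$, it follows that
$$F(\sigma+h)-F(\sigma)=U^*hU-U^*hNhU+U^*hNhNhU-\cdots,\tag{4}$$
with convergence in Hilbert–Schmidt norm.

Let $Z=F(\sigma)-y$ be the residual. The operator $\mathbb A=UZU^*$ has kernel
$$A(x,x')=\sum_{i,j}Z_{ij}\,\nabla u_i(x)\otimes\nabla u_j(x').$$
By (4),
$$J_y'(\sigma)h=\int h(x)\operatorname{tr}A(x,x)\,dx,\qquad J_y''(\sigma)(h,h)=\|U^*hU\|_{\rm HS}^2-2\operatorname{tr}(Nh\mathbb Ah).\tag{5}$$

## 3. Proof of Theorem A

We first treat the last term of (5) for constant coefficients. Let $\Pi$ be the Fourier multiplier with matrix symbol $\Pi(\xi)=\xi\otimes\xi/|\xi|^2$. Balls $B_\rho$ are centred at $0$.

**Lemma 1.** *Let $W(x,x')$ be real, smooth, symmetric, and harmonic in each variable on $B_3\times B_3$. Suppose that $A=\nabla_x\otimes\nabla_{x'}W$ is not identically zero and that $\operatorname{tr}A(x,x)\equiv0$. Let $\mathbb A$ be the operator with kernel $A$. Then $Q(h)=\operatorname{tr}(\Pi h\mathbb Ah)$ is positive definite on subspaces of $C_c^\infty(B_2)$ of every finite dimension.*

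*Proof.* **Step 1: the leading term at the diagonal.** The kernel $A$ is analytic. Hence there is $m\ge0$ with
$$A(x+t,x)=P(x,t)+O(|t|^{m+1}),\qquad x\in B_2,$$
where $P\not\equiv0$ is a homogeneous polynomial of degree $m$ in $t$. We claim that $P=\nabla_t^2p$, where $p(x,\cdot)$ is harmonic and homogeneous of degree $m+2$.

Symmetry of $W$ gives $P_{ab}=(-1)^mP_{ba}$. If $m=0$, then $P$ is symmetric and trace-free, and $p=\frac12t\cdot Pt$ works.

Let $m\ge1$. Each column of $A(\cdot,x)$ is the gradient of a harmonic function. So, with derivatives taken in $t$,
$$\partial_cP_{ab}=\partial_aP_{cb},\qquad\sum_a\partial_aP_{ab}=0 .$$
Because $P_{ab}=(-1)^mP_{ba}$, the tensor $\partial_cP_{ab}$ is also symmetric in $(c,b)$. It is therefore totally symmetric. In particular $P_{ab}-P_{ba}$ is constant in $t$, hence zero, and $m$ is even. Euler's identity now gives $P=\nabla^2p$ for
$$p=\frac{t\cdot Pt}{(m+1)(m+2)} .$$
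Finally $\nabla\Delta p=\operatorname{div}P=0$, so $\Delta p=0$ by homogeneity. This proves the claim.

**Step 2: oscillating test functions.** Extend $Q$ to the Hermitian form $\operatorname{tr}(\Pi h\mathbb A\bar h)$, which has the same positive index. For $h=\phi\,e^{i\lambda e\cdot x}$ with $|e|=1$ and $\phi\in C_c^\infty(B_2)$,
$$Q(h)=(2\pi)^{-d}\int\sum_{a,b}\Pi_{ab}(e+\xi/\lambda)\,\hat k_{ab}(\xi)\,d\xi,\qquad k(t)=\int\phi(x+t)A(x+t,x)\overline{\phi(x)}\,dx .$$
Here $k\in C_c^\infty$ and $k(t)=\int|\phi|^2P(x,t)\,dx+O(|t|^{m+1})$.

The symbol $\Pi$ is bounded, and smooth near $e$. Its Taylor remainder of order $m$ at $e$ is therefore $O(|\xi/\lambda|^{m+1})$ for all $\xi$. Expanding gives
$$Q(h)=\lambda^{-m}\int|\phi(x)|^2S(x,e)\,dx+O(\lambda^{-m-1}),\qquad S(x,\xi)=\sum_{a,b}P_{ab}(x,-i\partial_\xi)\Pi_{ab}(\xi).\tag{6}$$

**Step 3: the symbol changes sign.** For $g(\rho)=\frac14\rho\log\rho$ we have
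$$\partial_a\partial_b\,g(|\xi|^2)=\Pi_{ab}(\xi)+2\delta_{ab}\,g'(|\xi|^2).$$
Since $\operatorname{tr}P=0$ and $t\cdot Pt=(m+1)(m+2)p$, it follows that
$$S=(-i)^m(m+1)(m+2)\,p(x,\partial_\xi)\,g(|\xi|^2).$$
A homogeneous harmonic polynomial $p$ of degree $n$ satisfies $p(\partial)g(|\xi|^2)=2^ng^{(n)}(|\xi|^2)p(\xi)$. Indeed, this is immediate for $(\zeta\cdot\xi)^n$ with $\zeta\cdot\zeta=0$, and these polynomials span. As $g^{(m+2)}(1)=(-1)^mm!/4$, we obtain
$$S(x,e)=(2i)^m(m+2)!\;p(x,e).$$

The constant is real and nonzero. A nonzero spherical harmonic of positive degree has mean zero, so it takes both signs. Hence there are a direction $e$ and a ball $B'\subset B_2$ on which $S(\cdot,e)\ge c>0$. By (6), for any finite-dimensional space of amplitudes $\phi\in C_c^\infty(B')$, the form is positive definite once $\lambda$ is large. ∎

**Proof of Theorem A.** Let $B$ be centred at $0$. By (5), $\operatorname{tr}A(x,x)=0$ on $B$.

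**Step 1: blow-up.** Put
$$W(x,x')=\sum_{i,j}Z_{ij}\,(u_i(x)-u_i(0))(u_j(x')-u_j(0)),$$
so that $A=\nabla_x\otimes\nabla_{x'}W$. Since $Z\ne0$ and $U$ is injective, $UZU^*\neq0$, and so $W\not\equiv0$.

The function $W$ solves the conductivity equation in each variable. It therefore solves
$$\operatorname{div}_{x,x'}\big(\sigma(x)\sigma(x')\nabla_{x,x'}W\big)=0\quad\text{in }\Omega\times\Omega .$$
A nonzero solution of such an equation with Lipschitz coefficient cannot vanish to infinite order at a point [GL].

Let $\mu(\varepsilon)=\sup_{B_\varepsilon\times B_\varepsilon}|W|$. For some $\ell$, the ratio $\mu(\varepsilon)/\varepsilon^\ell$ is then unbounded along $\varepsilon=4^{-n}$. Keeping the indices at which this ratio reaches a new maximum, we obtain a sequence $\varepsilon\to0$ with
$$\mu(\varepsilon)\ge\varepsilon^\ell,\qquad\mu(4\varepsilon)\le4^\ell\mu(\varepsilon).$$

The functions $W_\varepsilon(x,x')=W(\varepsilon x,\varepsilon x')/\mu(\varepsilon)$ are uniformly bounded on $B_4\times B_4$. Apply the interior $C^{1,\alpha}$ estimate first in $x$, and then in $x'$ to $\nabla_xW_\varepsilon$ and its Hölder quotients. This bounds $A_\varepsilon=\nabla_x\otimes\nabla_{x'}W_\varepsilon$ in $C^\alpha(B_3\times B_3)$.

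Along a subsequence, $W_\varepsilon\to W_0$ and $A_\varepsilon\to A_0=\nabla_x\otimes\nabla_{x'}W_0$ uniformly on $B_3\times B_3$. The limit $W_0$ is symmetric and harmonic in each variable, and $\operatorname{tr}A_0(x,x)=0$. It vanishes when $x=0$ or $x'=0$, and $\sup_{B_1\times B_1}|W_0|=1$. Hence $A_0\not\equiv0$. Lemma 1 applies to $W_0$; call the resulting form $Q_0$.

**Step 2: convergence of the second term in (5).** Let $\mathbb A_\varepsilon$ be the operator on $L^2(B_2;\mathbb R^d)$ with kernel $A_\varepsilon$. It factors as $T\mathbb A_\varepsilon'T^*$, where $\mathbb A'_\varepsilon$ is the corresponding operator on $B_3$ and $T$ is the rescaled restriction (3).

All three factors have uniformly bounded Hilbert–Schmidt norm. So the singular values satisfy $s_j(\mathbb A_\varepsilon)\le Cj^{-3/2}$. Together with uniform convergence of the kernels, this gives $\mathbb A_\varepsilon\to\mathbb A_0$ in trace norm.

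Let $N_\varepsilon$ be the operator $N$ for $\sigma(\varepsilon\,\cdot)$ on $\Omega/\varepsilon$. These operators are uniformly bounded. For $E\in L^2(B_2;\mathbb R^d)$, any weak limit $E'\in L^2(\mathbb R^d;\mathbb R^d)$ of $N_\varepsilon E$ is curl-free and satisfies $\operatorname{div}(\sigma(0)E'-E)=0$. Thus $N_\varepsilon E\rightharpoonup\sigma(0)^{-1}\Pi E$.

For $h\in C_c^\infty(B_2)$ and $h_\varepsilon=h(\cdot/\varepsilon)$, scaling now yields
$$\operatorname{tr}(Nh_\varepsilon\mathbb Ah_\varepsilon)=\varepsilon^{d-2}\mu(\varepsilon)\operatorname{tr}(N_\varepsilon h\mathbb A_\varepsilon h)=\varepsilon^{d-2}\mu(\varepsilon)\Big(\frac{Q_0(h)}{\sigma(0)}+o(1)\Big).\tag{7}$$
The error is uniform on bounded subsets of a finite-dimensional space of functions $h$.

**Step 3: the first term in (5).** Fix $L$ with $2L>\ell+d-2$. By (3) with $\kappa=4$ and the arithmetic–geometric mean inequality, each restriction $\mathcal S_{4\rho}\to\mathcal S_\rho$ satisfies
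$$(s_1\cdots s_K)^{1/K}\le C_4/\sqrt K .$$
The product $s_1\cdots s_K$ is submultiplicative under composition, being the norm of the $K$-th exterior power. Choose $K$ with $C_4/\sqrt K\le4^{-L}$. Composing restrictions down to radius $2\varepsilon$ gives $s_K(1_{B_{2\varepsilon}}U)\le C\varepsilon^L$.

So $1_{B_{2\varepsilon}}U=U'+U''$, where $\operatorname{rank}U'<K$, $\|U''\|\le C\varepsilon^L$, and both parts have bounded Hilbert–Schmidt norm. The equation $U'^*h_\varepsilon U'=0$ imposes fewer than $K^2$ linear conditions on $h$. When it holds,
$$\|U^*h_\varepsilon U\|_{\rm HS}\le C\varepsilon^L\|h\|_\infty.\tag{8}$$

**Step 4: conclusion.** Given $n$, use Lemma 1 to choose a space of dimension $K^2+n$ on which $Q_0$ is positive definite. For each $\varepsilon$, (8) holds on a subspace of dimension at least $n$. On that subspace, for small $\varepsilon$, (5), (7) and (8) give
$$J_y''(\sigma)(h_\varepsilon,h_\varepsilon)\le\big(C\varepsilon^{2L}-c\,\varepsilon^{\ell+d-2}\big)\|h\|_\infty^2 ,$$
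with $c>0$ and $C$ independent of $\varepsilon$. The bracket is negative for small $\varepsilon$. ∎

**Proof of the Corollary.** By Theorem A, a second-order critical point satisfies $F(\sigma)=F(\sigma^\dagger)$. By completeness, $\Lambda_\sigma=\Lambda_{\sigma^\dagger}$. Lipschitz conductivities are determined by their Dirichlet-to-Neumann maps ([AP] for $d=2$, [CR] for $d\ge3$). This proves part 1.

In part 2, every subsequence has a further subsequence converging uniformly to a conductivity. By (4), the first two derivatives of $J$ converge along it. The limit is a second-order critical point with respect to $C_c^\infty(B)$, so it equals $\sigma^\dagger$ by the same argument. ∎

## 4. Proof of Theorem B

Write $\sigma=\sigma^\dagger$. Fix a real $0\ne\phi\in C_c^\infty(B)$ and set
$$g_\lambda=\sqrt2\,\phi\sum_{a=1}^d\cos(\lambda x_a),\qquad \Gamma=U^*(\phi^2/\sigma)U .$$
By unique continuation, $\Gamma\ne0$. The matrix $(\nabla u_i\cdot\nabla u_j)$ is a smooth Hilbert–Schmidt-valued function on $B$. Hence $\|U^*g_\lambda U\|_{\rm HS}=O(\lambda^{-n})$ for every $n$.

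We claim that
$$U^*g_\lambda Ng_\lambda U\to\Gamma\quad\text{in Hilbert–Schmidt norm}.\tag{9}$$
Let $E$ be a vector field that is smooth on $B$, and put $v_\lambda=\sqrt2\,(\lambda\sigma)^{-1}\phi\sum_aE_a\sin(\lambda x_a)$. With $e_a$ the coordinate vectors,
$$g_\lambda E-\sigma\nabla v_\lambda=\sqrt2\sum_a\cos(\lambda x_a)\,\phi\,(E-E_ae_a)+O(1/\lambda).$$
The $a$-th summand has divergence $\cos(\lambda x_a)\operatorname{div}(\phi(E-E_ae_a))$. This tends to zero weakly in $L^2$, hence strongly in $V^*$. Therefore $N(g_\lambda E)-\nabla v_\lambda\to0$ in $L^2$. For a second such field $E'$ we get
$$\langle Ng_\lambda E,\ g_\lambda E'\rangle\to\int\frac{\phi^2}\sigma\,E\cdot E' .$$
So (9) holds entrywise. The entries are dominated by $C\|\nabla u_i\|_{L^2(B)}\|\nabla u_j\|_{L^2(B)}$, which is square summable. This proves (9).

Let $\varepsilon=e^{-\lambda}+\|U^*g_\lambda U\|_{\rm HS}^{1/2}$, and for $\kappa\in\mathbb R$ put
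$$h=\varepsilon g_\lambda+\kappa\varepsilon^2\phi^2/\sigma .$$
Since $\varepsilon$ decays faster than any power of $\lambda$, we have $h\to0$ in $C_c^\infty(B)$ as $\lambda\to\infty$. By (4) and (9),
$$\frac{F'(\sigma)h}{\varepsilon^2}\to\kappa\Gamma,\qquad\frac{F(\sigma+h)-F(\sigma)}{\varepsilon^2}\to(\kappa-1)\Gamma,\qquad\frac{F'(\sigma+h)h}{\varepsilon^2}\to(\kappa-2)\Gamma .$$
The choice $\kappa=1$ proves part 1, and $\kappa=3/2$ proves part 2.

For part 3, let $Uc=e_1$, $Uc'=e_2$ and $Z=c\otimes c'+c'\otimes c\neq0$. Since $e_1\cdot e_2=0$, the matrix $Z$ is orthogonal to the range of $F'(\sigma)$. So $\sigma$ is a critical point of $J_y$ for $y=F(\sigma)-Z$. Theorem A provides $h\in C_c^\infty(B)$ with $J_y(\sigma+th)<J_y(\sigma)$ for all small $t\ne0$. Expanding the square gives $\langle Z,F(\sigma+th)-F(\sigma)\rangle<0$. Hence this difference lies outside the closed range. ∎

## 5. A stability estimate for Hilbert-space-valued potentials

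We return to the notation of Section 1.3. A solution of (SDP) will be viewed as a state with values in a Hilbert space. The next proposition shows that the resulting differential inequality still determines the potential.

Let $H$ be a separable complex Hilbert space with norm $|\cdot|$. Functions on $\Omega$ are extended by zero. Let $\|\cdot\|_*$ be the $L^2$ norm if $q^\dagger\in H^s$ with $s>d/2$, and the $L^\infty$ norm otherwise.

**Proposition 2.** *Let $p\in L^2(\Omega;H)$ and $\epsilon\ge0$. Suppose that for every complex $f\in H^d(\partial\Omega)$ there are $v_f\in H_0^2(\Omega;H)$ and $\rho_f\in L^2(\Omega)$ with*
$$|\Delta v_f-\psi_f\,p|\le M|v_f|+\rho_f\ \text{ a.e.},\qquad\|\rho_f\|_2\le\epsilon\|f\|.\tag{10}$$
*Then there are $C,\tau_0$, independent of $p$ and $\epsilon$, such that*
$$\|v_f\|_{H^2}\le C(\|p\|_2+\epsilon)\|f\|,\tag{11}$$
$$\|p\|_{H^{-1}(\mathbb R^d)}\le C\tau^{-\theta}\|p\|_*+e^{C\tau}\epsilon\qquad(\tau\ge\tau_0).\tag{12}$$

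### 5.1 Weights

Fix a ball $B^*\supset\overline\Omega$. We use the following phases $\Phi$ and exponents $\theta'$.

- For $d\ge3$: $\Phi(x)=(e+ie')\cdot x$, with $e,e'$ orthonormal, and $\theta'=1$.
- For $d=2$: identify $\mathbb R^2$ with $\mathbb C$, take $\Phi(x)=(x-x_0)^2$ with $x_0\in B^*$, and fix $\theta'\in(\theta,\frac12)$.

Two facts hold for large $\tau$, uniformly in $\Phi$.

**(W1)** For $v\in H_0^2(\Omega)$, $\ \|e^{-\tau\Phi}v\|_2\le C\tau^{-\theta'}\|e^{-\tau\Phi}\Delta v\|_2$. Summing over components, the same holds for $H$-valued $v$.

**(W2)** The equation $\Delta\psi=q^\dagger\psi$ has a solution $\psi=e^{\tau\Phi}(1+r_\tau)$ in $B^*$ with $\|r_\tau\|_{L^2(B^*)}\le C\tau^{-\theta'}$. If $q^\dagger\in H^s$ with $s>d/2$, the same bound holds in $L^\infty(B^*)$.

For $d\ge3$ these are the standard estimates of Sylvester and Uhlmann [SU]. The last one follows from their bound $\|r_\tau\|_{H^s(B^*)}\le C/\tau$.

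For $d=2$ we include a proof, following Bukhgeim's construction [Bu]. Let $\partial^{-1},\bar\partial^{-1}$ be the Cauchy transforms, and let $\chi\in C_c^\infty(\mathbb R^2)$ equal $1$ on $B^*$. Put $e_\tau=e^{\tau(\Phi-\bar\Phi)}$, which has modulus one. For $g$ supported in $\overline\Omega$ define
$$Tg=\tfrac14\,e_{-\tau}\,\partial^{-1}(e_\tau k),\qquad k=\chi\bar\partial^{-1}g .$$
Let $\beta=(1+\tau|x-x_0|^2)^{-1}$ and $\mu=\frac12\overline{(x-x_0)}\,\beta$. Then
$$\mu\,\partial e_\tau=(1-\beta)e_\tau,\qquad|\mu|\le\tau^{-1/2},\qquad|\partial\mu|\le\beta .$$
The first identity gives
$$\partial^{-1}(e_\tau k)=e_\tau\mu k+\partial^{-1}\big(e_\tau(\beta k-k\,\partial\mu-\mu\,\partial k)\big).\tag{13}$$

Put $n=1/\theta'>2$, so that $\|\beta\|_{L^n}\le C\tau^{-\theta'}$. If $g\in L^2$, then $k\in H^1$, which embeds in every $L^m$ with $2\le m<\infty$, and $\partial^{-1}$ is locally bounded on $L^2$. If $g\in L^\infty$, then $k\in W^{1,n}\subset L^\infty$, and $\partial^{-1}$ maps compactly supported $L^n$ functions to $L^\infty$. So (13) and Hölder's inequality give
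$$\|Tg\|_{L^2(B^*)}\le C\tau^{-\theta'}\|g\|_2,\qquad\|Tg\|_{L^\infty(B^*)}\le C\tau^{-\theta'}\|g\|_\infty .$$

Since $\Delta(e^{\tau\Phi}Tg)=e^{\tau\Phi}g$ in $B^*$, solving $r_\tau=T(q^\dagger(1+r_\tau))$ by contraction in $L^\infty(B^*)$ proves (W2).

For (W1), let $g=e^{-\tau\Phi}\Delta v$. The function $4e^{-\tau\Phi}\partial v$ is supported in $\overline\Omega$, and its $\bar\partial$-derivative is $g$. It therefore equals $\chi\bar\partial^{-1}g$, and so
$$e_\tau\,\chi\bar\partial^{-1}g=4\,\partial\big(e^{-\tau\bar\Phi}v\big).\tag{14}$$
Applying $\partial^{-1}$ gives $e^{-\tau\Phi}v=Tg$, which proves (W1).

### 5.2 Proof of Proposition 2

Multiply (10) by $|e^{-\tau\Phi}|$ for one fixed large $\tau$, and absorb the term $M|v_f|$ using (W1). With (2), this gives $\|\Delta v_f\|_2\le C(\|p\|_2+\epsilon)\|f\|$, and (11) follows.

For (12), let $f$ be the trace of the solution $\psi$ in (W2), so that $\psi_f=\psi$. This solution is harmonic in a fixed neighbourhood of $\partial\Omega$, so $\|f\|\le e^{C\tau}$. Write
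$$e^{-\tau\Phi}\Delta v_f=p+E_\Phi .$$
By (10),
$$|E_\Phi|\le|r_\tau||p|+M|e^{-\tau\Phi}v_f|+e^{C\tau}|\rho_f| .$$
By (W1), the middle term has $L^2$ norm at most $C\tau^{-\theta'}(\|p\|_2+\|E_\Phi\|_2)$. Hence, for large $\tau$,
$$\mathcal E:=\sup_\Phi\|E_\Phi\|_2\le C\tau^{-\theta'}\|p\|_*+e^{C\tau}\epsilon.\tag{15}$$

**Case $d\ge3$.** The function $e^{-\tau\Phi-i\xi\cdot x}$ is harmonic when $\xi$ lies on the $(d-2)$-sphere
$$\Sigma=\{\xi:\ e\cdot\xi=0,\ |\xi+\tau e'|=\tau\}.$$
Since $v_f\in H^2_0$, testing $\Delta v_f$ against this function gives $\hat p=-\hat E_\Phi$ on $\Sigma$.

Take $\chi\in C_c^\infty$ equal to $1$ on $\Omega$. Then $E_\Phi=\chi E_\Phi$, so Cauchy–Schwarz gives $|\hat E_\Phi|^2\le C\,|\hat\chi|*|\hat E_\Phi|^2$. The area of $\Sigma$ inside any unit ball is bounded independently of $\tau$, and $\hat\chi$ decays rapidly. Therefore
$$\int_\Sigma|\hat p|^2\,dS\le C\mathcal E^2 .$$

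On $\Sigma$ we have $|\xi|=2\tau\sin(\alpha/2)$, where $\alpha$ is the polar angle measured from the point $0\in\Sigma$. The area element in $\alpha$ is $c_d\,\tau^{d-2}\sin^{d-3}\alpha\,d\alpha$. So the image of $dS$ under $\xi\mapsto\varrho=|\xi|$ is
$$c_d\,\varrho^{d-3}\big(1-\varrho^2/4\tau^2\big)^{(d-4)/2}\,d\varrho,\qquad0<\varrho<2\tau .$$
The last factor is comparable to $1$ for $\varrho\le\tau$. Averaging over all rotations of the frame $(e,e')$ therefore gives
$$\int_{|\xi|\le\tau}|\hat p(\xi)|^2\,|\xi|^{-2}\,d\xi\le C\mathcal E^2 .$$
Frequencies above $\tau$ contribute at most $C\tau^{-1}\|p\|_2$ to the $H^{-1}$ norm. With (15), this proves (12).

**Case $d=2$.** Define
$$I_\tau k(x_0)=\frac{2\tau}\pi\int e_\tau k\,dx .$$
This is the Fourier multiplier $e^{-i\xi_1\xi_2/4\tau}$. For $k\in H^1(\mathbb R^2;H)$ supported in $\operatorname{supp}\chi$,
$$\|I_\tau k-k\|_2\le C\tau^{-1/2}\|k\|_{H^1},\qquad\|I_\tau k\|_\infty\le C(\log\tau)^{1/2}\|k\|_{H^1}.\tag{16}$$
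The first bound follows from the form of the multiplier. For the second, let $k'$ be a mollification of $k$ at scale $1/\tau$. Then
$$|I_\tau k'|\le C\|\widehat{k'}\|_{L^1}\le C(\log\tau)^{1/2}\|k\|_{H^1},\qquad|I_\tau(k-k')|\le C\tau\|k-k'\|_{L^1}\le C\|k\|_{H^1}.$$

Let $k_0=\chi\bar\partial^{-1}p$, which does not depend on $x_0$. The right side of (14) has integral zero. Taking $v=v_f$ there gives, for every $x_0\in B^*$,
$$I_\tau k_0(x_0)=-I_\tau\big(\chi\bar\partial^{-1}E_\Phi\big)(x_0).$$
By (16),
$$\|k_0\|_{L^2(B^*)}\le C(\log\tau)^{1/2}\mathcal E+C\tau^{-1/2}\|p\|_2 .$$
Since $p=\bar\partial k_0$ in $B^*$ and $p$ is supported in $\overline\Omega$, we have $\|p\|_{H^{-1}}\le C\|k_0\|_{L^2(B^*)}$. Now (15) and $\theta<\theta'$ give (12). ∎

## 6. Proof of Theorem C

By (2), $z^\dagger\in\mathbb X_0$ and $D$ is bounded. In parts (b) and (c), $q^\dagger\in H^s$, and interior regularity gives $\|q^\dagger\psi_j\|_{H^s}\le C\|\psi_j\|_{L^2(\Omega)}$. So $z^\dagger\in\mathbb X_s$ by (2).

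### 6.1 From the lifted problem to Proposition 2

Let $X$ be as in (a), in which case we put $s=\eta=0$, or as in (b). Write $X=\sum_nz_n\otimes z_n$. Collect the components of the $z_n$ into objects with values in $H=\ell^2$, indexed by $n$:
$$t\in H,\qquad q,\ w_j,\ u_j:\Omega\to H .$$
The first entry of $\mathcal DX-Y$ gives $\big||t|^2-1\big|\le\eta$.

For $f=\sum c_jf_j$ put $w_f=\sum c_jw_j$ and $u_f=\sum c_ju_j$. Define
$$p=q-q^\dagger t,\qquad\tilde v_f=u_f-\psi_ft=-G(w_f-q^\dagger\psi_ft).$$
Then $\tilde v_f$ vanishes on $\partial\Omega$, $\|\tilde v_f\|_{H^{s+2}}\le C\|f\|$, and
$$\Delta\tilde v_f-\psi_f\,p=w_f-\psi_f\,q .$$

**The interior inequality.** Let $\nu(x)$ be the operator norm of $(\mathcal CX(x))_+$. The key step is to test $\mathcal CX(x)$ with the $x$-dependent vector $(-\psi_f(x),c_1,c_2,\dots)$. This gives
$$|w_f-\psi_fq|^2\le M^2|u_f-\psi_ft|^2+\nu\,\big(|\psi_f|^2+\|f\|^2\big).$$
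Using (2), we obtain
$$|\Delta\tilde v_f-\psi_f\,p|\le M|\tilde v_f|+C\sqrt\nu\,\|f\|,\qquad\|\sqrt\nu\|_2\le C\sqrt\eta.\tag{17}$$

**The normal derivative.** Let $g_f$ be the normal derivative of $\tilde v_f$. Take real $f$ and $f'=\sum c_i'f_i$, and consider the functional
$$L(t_0,m)=\sum_{i,j}c_i'c_j\,(m_{ij}-t_0y_{ij})$$
on the target space of $D$. It has norm at most $C\|f\|\|f'\|$ and annihilates $(1,y)$. By Green's formula,
$$\int_{\partial\Omega}g_ff'=\int_\Omega(\Delta\tilde v_f)\,u^0_{f'}=\big(L(Dz_n)\big)_n .$$
Therefore
$$\Big|\int_{\partial\Omega}g_ff'\Big|^2=\langle(\mathcal DX-Y)L,L\rangle\le C\eta\,\|f\|^2\|f'\|^2 .$$
Sum this over an orthonormal basis $f'$ of $H^{2d}(\partial\Omega)$, whose embedding into $H^d(\partial\Omega)$ is Hilbert–Schmidt. The result is
$$\|g_f\|_{H^{-2d}(\partial\Omega;H)}\le C\sqrt\eta\,\|f\|.\tag{18}$$
By linearity, (18) also holds for complex $f$.

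### 6.2 Exactness

Here $\eta=0$. By (18), $\tilde v_f\in H_0^2$, so (17) is hypothesis (10) with $\epsilon=0$.

Testing $\mathcal CX\preceq0$ with $(1,0,0,\dots)$ gives $|q|\le M|t|=M$, so $p$ is bounded. Letting $\tau\to\infty$ in (12) gives $p=0$. Then (11) gives $\tilde v_f=0$ for all $f$.

Thus $q=q^\dagger t$ and $w_j=q^\dagger\psi_jt$, which says that $z_n=t_nz^\dagger$ for every $n$. Since $|t|=1$, we conclude that $X=X^\dagger$. This proves (a).

### 6.3 Stability

The functions $\sigma(X)$, $X\in\mathcal K$, are bounded in $H^{s+2}$, so we may assume that $\eta$ is small.

Interpolating (18) with $\|g_f\|_{H^{s+1/2}}\le C\|f\|$ gives $\|g_f\|_{H^{1/2}}\le C\eta^\gamma\|f\|$ for some $\gamma=\gamma(s,d)\in(0,\frac12)$. By the trace theorem there is $v_f\in H_0^2(\Omega;H)$ with
$$\|v_f-\tilde v_f\|_{H^2}\le C\eta^\gamma\|f\| .$$
By (17), hypothesis (10) holds with $\epsilon=C\eta^\gamma$.

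The trace bound gives $\|p\|_{H^s(\mathbb R^d)}\le C$. Hence $\|p\|_2\le C\|p\|_{H^{-1}}^{s/(s+1)}$ by interpolation. Inserting this in (12) and using Young's inequality,
$$\|p\|_{H^{-1}}\le C\tau^{-\theta(s+1)}+Ce^{C\tau}\eta^\gamma .$$
Choose $\tau=c\,|\log\eta|$ with $c$ small. Then $\|p\|_2\le C|\log\eta|^{-\theta s}$.

By (11), $\tilde v:=\tilde v_{f_1}$ obeys the same bound in $H^2$. Interpolating with its bound in $H^{s+2}$ gives
$$\|\tilde v\|_{H^{r+2}}\le C|\log\eta|^{-\theta(s-r)} .$$
Finally, $X(1,0,0)=\sum_nt_nz_n$, and so
$$u_1\big(X(1,0,0)\big)-\sqrt{\sigma^\dagger}=\langle\tilde v,t\rangle_H+(|t|^2-1)\sqrt{\sigma^\dagger}.$$
Both functions on the left are bounded in $H^{s+2}$, and multiplication by $H^{s+2}$ functions is bounded on $H^{r+2}$. Taking the difference of their squares proves (b).

### 6.4 The iteration

By (2) and Sobolev embedding, the maps $a_x:z\mapsto a(z)(x)$ and $b_x:z\mapsto b(z)(x)$ are bounded from $\mathbb X_s$ to $\ell^2$, uniformly in $x$. Since
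$$\mathcal CX(x)=a_xXa_x^*-M^2\,b_xXb_x^* ,$$
the map $\mathcal T=(\mathcal D,\mathcal C)$ is bounded from the symmetric Hilbert–Schmidt operators into $\mathrm{HS}\times L^2(\Omega;\mathrm{HS})$. The set $\mathcal K$ is closed and convex in the Hilbert–Schmidt norm, has diameter at most $2R^2$, and contains $X^\dagger$.

Let $\delta'=\|Y^\delta-Y\|_{\rm HS}\le C\delta$, and define the closed convex set
$$\mathcal Q=\{Y^\delta\}\times\{S:\ S(x)\preceq0\text{ a.e.}\}.$$
Put $\mathsf r_k=\mathcal TX_k-P_{\mathcal Q}\mathcal TX_k$ and $d_k=\|\mathsf r_k\|$. The iteration reads
$$X_{k+1}=P_{\mathcal K}(X_k-\omega\mathcal T^*\mathsf r_k).$$
This is projected gradient descent for $\frac12\operatorname{dist}(\mathcal TX,\mathcal Q)^2$, whose gradient is $\|\mathcal T\|^2$-Lipschitz. As $\omega\|\mathcal T\|^2\le1$, the sequence $d_k$ is nonincreasing.

The point $(Y^\delta,\mathcal CX^\dagger)$ lies in $\mathcal Q$, at distance $\delta'$ from $\mathcal TX^\dagger$. The variational inequality for $P_{\mathcal Q}$ therefore gives
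$$\langle\mathsf r_k,\mathcal T(X_k-X^\dagger)\rangle\ge d_k^2-\delta'd_k .$$
Since $P_{\mathcal K}$ is nonexpansive,
$$\|X_{k+1}-X^\dagger\|_{\rm HS}^2\le\|X_k-X^\dagger\|_{\rm HS}^2-\omega\,d_k(d_k-2\delta').$$

If $d_k>3\delta'$, then $d_i\ge d_k>3\delta'$ for all $i\le k$. Summing the last inequality then gives $(k+1)\,\omega\,d_k^2/3\le4R^4$. In all cases,
$$d_k\le C(\delta+k^{-1/2}).$$
The residual of $X_k$ with respect to the exact data $Y$ is at most $d_k+\delta'$. Part (b) now gives (c) when this bound is small. Otherwise (c) follows from the uniform bound on $\sigma(X_k)$ in $H^{s+2}$. ∎
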